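\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cW}{\mathcal W}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\bX}{\overline X}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sys}{sys}

\begin{document}

\title[Stationarity of Patterson--Sullivan measure]{Patterson--Sullivan measure is stationary with exponential moment exactly for strongly positively recurrent actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
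Furstenberg realized Lebesgue measure as the hitting measure of a random walk on a lattice, and Eskin and Rafi recently did the same for Thurston measure. We find necessary and sufficient conditions for such a theorem, in a class of actions that includes CAT$(-1)$ spaces, rank one manifolds, and all non-elementary subgroups of mapping class groups. Patterson--Sullivan measure is the hitting measure of a walk with finite first moment if and only if the orbit has purely exponential growth. The moment can be exponential if and only if the action is strongly positively recurrent. A walk has absolutely continuous hitting measure exactly when it attains equality in Guivarc'h's inequality. For mapping class groups, Thurston measure is compatible with all word moments of order less than one, while a finite first word moment forces a drop in Hausdorff dimension.
\end{abstract}

\maketitle

\section{Introduction}

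A discrete group of isometries of the hyperbolic plane produces measures on the circle at infinity in two ways. One can weight the points of an orbit by their distance and push the mass to infinity. This gives the Patterson--Sullivan measure, which for a lattice is Lebesgue measure. One can also run a random walk on the group and record where it lands. Both constructions make sense in many other spaces, Teichm\"uller space among them. We determine when the second reproduces the first with a walk of finite first, or finite exponential, moment.

\subsection*{Boundaries and random walks}
Throughout, $(X,d)$ is a proper geodesic space with base point $o$, and $\Gamma$ is a group, not virtually cyclic, acting properly on $X$ by isometries. We write $|g|=d(o,go)$ and assume that the growth rate
\[
\delta=\limsup_{t\to\infty}\tfrac1t\log\#\{g:|g|\le t\}
\]
is finite. Let $\bX=X\cup\partial X$ be the horofunction compactification, so that $b_z(x,y)=d(x,z)-d(y,z)$ extends continuously to $z\in\bX$. A \emph{Patterson--Sullivan measure} is a probability measure $\nu$ on $\partial X$ with
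\[
H(g,\xi):=\frac{d(g\nu)}{d\nu}(\xi)=e^{\delta b_\xi(o,go)}.
\]
Such a measure always exists \cite{Cou}, and we fix one.

An element $\phi$ is \emph{contracting} if $j\mapsto\phi^jo$ is a quasi-geodesic and there is $C$ such that every geodesic staying $C$ away from it has nearest-point projection to it of diameter at most $C$. A probability measure $\mu$ on $\Gamma$ is \emph{non-elementary} if the semigroup generated by its support contains two independent contracting elements. Let $g_n$ be the product of $n$ independent $\mu$-steps. If $g_no$ converges almost surely to a point of $\partial X$, the law of the limit is the \emph{hitting measure}. We say that $\mu$ has finite \emph{first moment} if $\sum\mu(g)|g|<\infty$, and finite \emph{exponential moment} if $\sum\mu(g)e^{a|g|}<\infty$ for some $a>0$. With finite first moment, the asymptotic entropy $h$ and the drift $\ell=\lim\EE|g_n|/n$ satisfy Guivarc'h's inequality
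\[
h\le\delta\ell .
\]

\subsection*{Inverse theorems}
An inverse theorem starts from $\nu$ and produces $\mu$. Furstenberg \cite{Fur} proved one for lattices in semisimple Lie groups. Eskin and Rafi \cite{ER} proved one for the mapping class group acting on Teichm\"uller space, with an exponential moment. The moment matters, since it is what lets theorems on random products be applied to $\nu$-typical geodesics.

We show that the available moments are governed by two standard conditions on the orbit. The action has \emph{purely exponential growth} if $\#\{|g|\le t\}\asymp e^{\delta t}$. In a CAT$(-1)$ space this is equivalent to finiteness of the Bowen--Margulis--Sullivan measure \cite{Rob}. For $\varrho>0$, let $\Gamma^\varrho$ be the set of $g$ such that some geodesic from $B(o,\varrho)$ to $B(go,\varrho)$ has its interior outside $\Gamma B(o,\varrho)$. The action is \emph{strongly positively recurrent}, or statistically convex cocompact, if some $\G am^\varrho$ has growth rate less than $\delta$ \cite{ACT,Yang,ST}. This holds for cocompact actions, geometrically finite Kleinian groups, and the mapping class group.

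\subsection*{Main theorem}
The spaces we consider need only behave like a CAT$(-1)$ space along one axis.

\begin{definition}\label{def:exp}
A contracting element $\phi$ is \emph{exponentially contracting} if for every $c>0$ there are $k\in\mathbb N$, $C>0$ and $\kappa\in(0,1)$ with the following property. If a geodesic $[x,y]$ passes within $c$ of both $go$ and $g\phi^ko$ for $n$ distinct $g\in\Gamma$, then
\[
|d(x,y)-d(x,y')-d(x',y)+d(x',y')|\le C\kappa^n
\]
for all $x'\in B(x,c)$ and $y'\in B(y,c)$.
\end{definition}

Balls are closed. Examples are the loxodromic elements in CAT$(-1)$ spaces, the translations along rank one geodesics of Hadamard manifolds, and all pseudo-Anosov maps; see Sections~\ref{sec:prelim} and~\ref{sec:teich}.

\begin{theorem}\label{thm:main}
Suppose that $\Gamma$ has an exponentially contracting element. The following are equivalent.
\begin{enumerate}
\item[(i)] The action has purely exponential growth.
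\item[(ii)] $\nu$ is the hitting measure of a measure $\mu$ with full support and finite first moment.
\item[(iii)] Some non-elementary $\mu$ with finite first moment has $h=\delta\ell$.
\end{enumerate}
They remain equivalent when {\rm(i)} is replaced by strong positive recurrence, and first moment by exponential moment in {\rm(ii)} and {\rm(iii)}.
\end{theorem}

Conditions (ii) and (iii) are linked by a statement about individual walks.

\begin{theorem}\label{thm:equality}
Suppose that $\Gamma$ has an exponentially contracting element, and let $\mu$ be non-elementary with finite first moment. Then $h=\delta\ell$ if and only if $\mu$ has a hitting measure that is absolutely continuous with respect to $\nu$. In that case the action has purely exponential growth.
\end{theorem}

We do not know whether an analogue of Theorem~\ref{thm:main} holds for all actions with a contracting element.

\subsection*{Word moments and dimension}
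Let $S$ be a surface of finite type whose Teichm\"uller space $X$ has complex dimension at least two. Both theorems apply to every non-elementary subgroup of $\Mod(S)$. For the whole group, $\delta=\dim\MF$ and we can say more. Let $\rho$ be a function on $\MF$ that is positive away from $0$ and homogeneous of degree one. Let $\nu_\rho$ be the probability measure on $\PMF$ obtained by projecting Thurston measure on $\{\rho\le1\}$. Write $\|g\|$ for word length.

\begin{theorem}\label{thm:mod}
\begin{enumerate}
\item[(a)] If $\rho$ is Lipschitz in train-track coordinates, then $\nu_\rho$ is the hitting measure of a fully supported $\mu$ on $\Mod(S)$ that has finite exponential Teichm\"uller moment and satisfies $\sum\mu(g)\|g\|^p<\infty$ for every $p<1$.
\item[(b)] If $\mu$ is non-elementary with finite first Teichm\"uller moment, then its hitting measure on $\PMF$ has Hausdorff dimension at most
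\[
\dim\PMF-\frac{\delta\ell-h}{2\ell}.
\]
In particular, it has full dimension only if it is absolutely continuous.
\item[(c)] Suppose that $\sum\mu(g)\|g\|<\infty$ and that the support of $\mu$ generates a non-elementary subgroup as a semigroup. Then $h<\delta\ell$, and the hitting measure has dimension less than $\dim\PMF$.
\end{enumerate}
\end{theorem}

Part (a) contains the main theorem of \cite{ER}, and our proof is independent of theirs. Under the hypothesis of (c), the hitting measure is singular by Gadre--Maher--Tiozzo \cite{GMT}, following Gadre \cite{Gad}. Thus the range $p<1$ in (a) is sharp. Part (c) upgrades their singularity theorem to a dimension drop.

\subsection*{Historical remarks and earlier work}
Furstenberg's proof discretizes Brownian motion. The method was developed in \cite{LS,BL}, and for recent versions in locally compact groups see \cite{ALSW}. It needs a diffusion that already has the right hitting measure. Connell and Muchnik \cite{CM} removed this need in hyperbolic spaces by writing the constant function as a positive sum of the ``spikes'' $H(g,\cdot)$. They obtained a first moment for cocompact CAT$(-1)$ actions. Li \cite[Appendix]{LNP} obtained an exponential moment for convex cocompact Kleinian groups. Eskin and Rafi adapted the spike method to Teichm\"uller space, using period coordinates and exponential mixing; they also cite work in progress with Cantrell and Pan on hyperbolic groups. At the other extreme, finitely supported walks on cocompact Fuchsian groups have singular hitting measures \cite{Ben,KT}.

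Statements like Theorem~\ref{thm:equality} are known for hyperbolic and geometrically finite groups. See \cite{BHM11,GMM,GT}, which use Ancona inequalities and superexponential moments. The counterpart for geodesic flows is due to Otal and Peign\'e \cite{OP}.

\subsection*{Outline of the proof}
We take the subtraction of spikes from \cite{CM}. From \cite{ER} we take the idea of using only spikes with good backward statistics. Our use of shadows and of translates of one contracting segment, which we call walls, follows Yang \cite{Yang} and Coulon \cite{Cou}.

Section~\ref{sec:return} shows that the two recurrence conditions give integrability, respectively exponential integrability, of the time needed to reach the next wall. Section~\ref{sec:spikes} bounds the oscillation and the overlap of spikes. Both bounds count the walls crossed by a ray, so we need no metric on the boundary. In Section~\ref{sec:construction} we define $\mu$ by an explicit recursion. Its moment satisfies an inequality with a small multiple of the same moment on the right. This replaces mixing and large deviations, and it loses no integrability.

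The converse statements are in Section~\ref{sec:converse}. The main observation there is that $h=\delta\ell$ bounds the relative entropy of the averaged convolution powers of $\mu$ with respect to Patterson's approximations to $\nu$. Section~\ref{sec:teich} treats Teichm\"uller space.

\subsection*{Order of the constants}
The element $\phi$ determines $D$. We then choose the separation threshold $r$ and the wall length $n_0$, which determine $R$ and $M$. Next come the cutoff $T_0$ for return times, then the constants $K$ and $A$ that depend on it, then the subtraction rate $\ep$, and last the moment exponent $a$. We write $\prec$ and $\asymp$ for inequalities up to a multiplicative constant. In Sections~\ref{sec:prelim}--\ref{sec:construction} these constants never depend on $T_0$, $\ep$ or $a$.

\section{Preliminaries}\label{sec:prelim}

Here we introduce walls and their shadows, and we state the results on random walks that we quote. Until Section~\ref{sec:teich}, $\phi$ is a fixed exponentially contracting element.

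\subsection*{Gromov products}
For $x,y\in X$ and $z\in\bX$, let $(x|z)_y=\frac12(d(x,y)-b_z(x,y))$. This is nonnegative and $1$-Lipschitz in $x$ and in $y$, and $(x|z)_y+(y|z)_x=d(x,y)$. Put $m_g(z)=(o|z)_{go}$. Then
\begin{equation}\label{eq:H}
H(g,\xi)=e^{\delta|g|-2\delta m_g(\xi)}.
\end{equation}
Since $H(g,\cdot)$ has integral one, for $g,g'\in\Gamma$ we have
\begin{equation}\label{eq:markov}
g\nu\{\xi:(go|\xi)_{g'o}\le u\}\le e^{2\delta u-\delta d(go,g'o)}.
\end{equation}

\subsection*{Walls}
For $n_0\ge1$ put $L=\frac12|\phi^{2n_0}|$ and $\pi(z)=\frac12b_z(\phi^{-n_0}o,\phi^{n_0}o)$. The function $\pi\colon\bX\to[-L,L]$ is continuous, is $1$-Lipschitz on $X$, and vanishes at $o$.

\begin{lemma}\label{lem:contract}
There is $D\ge1$, independent of $n_0$, such that the following hold for every geodesic $[x,y]$.
\begin{enumerate}
\item[(a)] If $|j|\le n_0$ and $\pi(x)+D<\pi(\phi^jo)<\pi(y)-D$, then $[x,y]$ meets $B(\phi^jo,D)$.
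\item[(b)] If $|\pi(x)-\pi(y)|>D$, then $[x,y]$ meets $B(\phi^jo,D)$ for some $|j|\le n_0$.
\item[(c)] Given $c$ and $n_0$, let $m$ be large. If $[x,y]$ passes within $c$ of $\phi^{-m}o$ and later of $\phi^mo$, then $\pi(x)<-L+D$ and $\pi(y)>L-D$.
\item[(d)] There is a finite set $\Sigma\subset\Gamma$ such that, for each $z\in\bX$ and each sign, $\pm\pi(sz)>L-D$ for some $s\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are standard properties of contracting sets; see \cite[\S2]{Yang} and \cite{Cou}. The segments $\{\phi^jo:|j|\le n_0\}$ are uniformly contracting. A geodesic whose endpoints have distant projections to such a segment passes near all of the segment between the projections. Consequently $\pi(z)$ is uniformly close to the value of $\pi$ at the projection of $z$, and (a)--(c) follow. For (d), choose $s_0$ so that $\langle\phi\rangle o$ and $s_0\langle\phi\rangle o$ have bounded projections to each other. For any $z\in X$, one of $z$ and $s_0^{-1}z$ projects to $\langle\phi\rangle o$ uniformly near $o$. Apply $\phi^{\pm n_0}$ to that point, and pass to $\bX$ by continuity.
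\end{proof}

Let $k$ be given by Definition~\ref{def:exp} for $c=D$. Fix $r\ge|\phi^k|+10D$, and then $n_0\ge k$ with $L>7r$. Put $R=D+\max_{|j|\le n_0}|\phi^j|$.

A \emph{wall} is a pair $w=(g_w,\pm)\in\Gamma\times\{\pm\}$. It has coordinate $\pi_w(z)=\pm\pi(g_w^{-1}z)$, \emph{center} $o_w=g_wo$, and \emph{time} $|w|=|g_w|$. For $1\le j\le6$, let
\[
\cW_j(x,z)=\{w:\pi_w(x)<-jr,\ \pi_w(z)>jr\},\qquad \cW_j(z)=\cW_j(o,z)\cup\{*\}.
\]
Here $*$ is a dummy wall with $g_*=1$. Different values of $j$ leave room for errors of size $D$. For $w\ne*$, $x\in X$ and $z\in\bX$, Lemma~\ref{lem:contract} and continuity give:
\begin{enumerate}
\item[(W1)] If $\pi_w(x)$ and $\pi_w(z)$ lie on opposite sides of $[-D,D]$, then $(x|z)_{o_w}\le D$.
\item[(W2)] If $(x|z)_{o_w}>R$, then $|\pi_w(x)-\pi_w(z)|\le D$.
\end{enumerate}
We often use two special cases of (W2):
\begin{enumerate}
\item[(W3)] If $|w|<(x|z)_o-R$, then $|\pi_w(x)-\pi_w(z)|\le D$.
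\item[(W4)] If $|w|>d(o,x)+R$, then $|\pi_w(x)-\pi_w(o)|\le D$.
\end{enumerate}
By (W1), every $w\in\cW_1(z)$ has $b_z(o,o_w)\ge|w|-2D$ and $(o_w|z)_o\ge|w|-D$. Let $N_z(s,t)$ be the number of walls of $\cW_1(z)$ with time in $[s,t]$.

\subsection*{Shadows}
Call $w$ \emph{$j$-visible} if $w=*$ or $\pi_w(o)<-jr$. Its \emph{shadow} is $S_j(w)=\{\xi\in\partial X:w\in\cW_j(\xi)\}$. Let $\Gamma_n=\{g:n\le|g|<n+1\}$.

\begin{lemma}\label{lem:shadow}
\begin{enumerate}
\item[(a)] There is $M$ with $N_z(t,t+1)\le M$ for all $z$ and $t$.
\item[(b)] If $w$ is $j$-visible, then $\nu\asymp e^{-\delta|w|}g_w\nu$ on $S_j(w)$, and $\nu(S_j(w))\asymp e^{-\delta|w|}$.
\item[(c)] Each orbit point is boundedly close to the center of a $6$-visible wall $w\neq*$. Moreover $\#\Gamma_n\prec e^{\delta n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w,v\in\cW_1(o,z)$ have times within $1$ of each other. For some $z'\in\{o,z\}$ we have $|\pi_w(o_v)-\pi_w(z')|>D$. By (W2) and (W1),
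\[
d(o_v,o_w)\le2R+b_{z'}(o_v,o_w)\le2R+2D+1.
\]
Properness gives (a). By Lemma~\ref{lem:contract}(d), both sets $\{\pm\pi>6r\}$ have positive $\nu$-measure. With \eqref{eq:H} and (W1), this gives (b). Lemma~\ref{lem:contract}(d) for $z=g^{-1}o$ gives the first part of (c), and the second then follows from (a) and (b).
\end{proof}

\subsection*{Random walks}
The following results are used only in Sections~\ref{sec:converse} and~\ref{sec:teich}. Let $\mu$ be non-elementary with finite first moment. Choi \cite{Choi}, building on Gou\"ezel \cite{Gou}, proved:
\begin{enumerate}
\item[(R1)] $\ell>0$, and $\mathbb P(|g_n|\le\ell'n)$ decays exponentially for every $\ell'<\ell$.
\item[(R2)] The variables $(o|g_{n+m}o)_{g_no}$, for $n,m\ge0$, have uniformly bounded means. They have uniform exponential tails if $\mu$ has finite exponential moment.
\end{enumerate}
If the walk converges to $\xi$, then (R2) passes to $m_{g_n}(\xi)$ by Fatou's lemma. Let $\Phi(g)$ be the probability that the walk ever visits $g$. Blach\`ere, Ha\"issinsky and Mathieu \cite{BHM08} proved that $\frac1n\EE[-\log\Phi(g_n)]\to h$ for transient walks of finite entropy. By subadditivity, we get:
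\begin{enumerate}
\item[(R3)] $\EE\log\Phi(g_n)\le-nh$ for all $n$.
\end{enumerate}

\subsection*{Two examples}
In a CAT$(-1)$ space, the quantity in Definition~\ref{def:exp} is $O(e^{-d(x,y)})$ by strong hyperbolicity \cite{NS}, and $n\prec1+d(x,y)$ by properness. So every loxodromic element is exponentially contracting.

Now let $X$ be a Hadamard manifold, and let $\phi$ translate a geodesic with no nonzero perpendicular parallel Jacobi field. Then $\phi$ is contracting \cite{BF}. If $k$ is large, the flat strip theorem forces each geodesic from $B(x,c)$ to $B(y,c)$ to run very close to the axis of $g\phi g^{-1}$ for a long time. On that piece, the norm of a perpendicular Jacobi field vanishing at the initial point at least doubles. Otherwise a limit would give a nonzero bounded, hence parallel, Jacobi field on the axis. These norms are nondecreasing, so the mixed second derivative of $d$ is $O(\kappa^n)$ on $B(x,c)\times B(y,c)$. Integrating shows that $\phi$ is exponentially contracting.

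\section{Return times}\label{sec:return}

We now translate the two recurrence conditions into tail bounds for
\[
T(\xi)=\inf\{|v|:v\in\cW_4(\xi),\ |v|>R+4D\}.
\]
For $w\in\cW_1(\xi)$, write $T_w=T(g_w^{-1}\xi)$.

\begin{lemma}\label{lem:next}
If $w\in\cW_1(\xi)$ and $T_w<\infty$, then some $v\in\cW_3(\xi)$ has $|w|<|v|\le|w|+T_w$.
\end{lemma}

\begin{proof}
Take $v\in\cW_4(o_w,\xi)$ with $d(o_w,o_v)=T_w$. By (W1), $|v|\ge b_\xi(o,o_w)+b_\xi(o_w,o_v)\ge|w|+T_w-4D>|w|+R$. Now apply (W4) with $x=o_w$.
\end{proof}

For a $3$-visible wall $w$ and a function $\chi\ge0$, Lemma~\ref{lem:shadow}(b) gives
\begin{equation}\label{eq:cond}
\int_{S_3(w)}\chi(T_w)\,d\nu\prec\nu(S_3(w))\int\chi(T)\,d\nu.
\end{equation}
Apply Lemma~\ref{lem:next} to the last wall before time $t$, and sum \eqref{eq:cond} over the possibilities for that wall. By Lemma~\ref{lem:shadow}(a), we get
\begin{equation}\label{eq:tight}
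\nu\{\xi:\cW_3(\xi)\text{ has no time in }[t-u,t]\}\prec\sum_{j\ge u}\nu(T>j)\qquad(t\ge0,\ u\in\mathbb N).
\end{equation}

The next lemma moves a gap between walls to a later time.

\begin{lemma}\label{lem:insert}
There is $C$ with the following property. Let $Z\subset\partial X$ be Borel and $i\le5$. Suppose that, for each $\xi\in Z$, the set $\cW_i(\xi)$ has no time in $(t,t']$. Then for every $j$-visible $w\ne*$ there is $E_w\subset S_j(w)$ with $\nu(E_w)\succ\nu(Z)\nu(S_j(w))$ such that, for each $\zeta\in E_w$, the set $\cW_{i+1}(\zeta)$ has no time in $[|w|+t+C,|w|+t'-C]$.
\end{lemma}

\begin{proof}
Let $E_w$ consist of the points $\zeta=g_ws\xi$ with $\xi\in Z$, $s\in\Sigma$ and $\pi_w(\zeta)>6r$. Lemmas~\ref{lem:contract}(d) and~\ref{lem:shadow}(b) give the measure bound. If $v\in\cW_{i+1}(\zeta)$ and $|v|\ge|w|+C$, then $v\in\cW_i(g_wso,\zeta)$ by (W4). By (W1), $d(g_wso,o_v)=b_\zeta(o_w,o_v)+O(1)=|v|-|w|+O(1)$. Translate back by $(g_ws)^{-1}$.
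\end{proof}

Put
\[
Q_n=\frac1n\sum_{g\in\Gamma}e^{-(\delta+1/n)|g|}.
\]
This sequence is bounded, by Lemma~\ref{lem:shadow}(c). The next proposition is a version of the finiteness criteria of \cite{DOP,PS}.

\begin{proposition}\label{prop:PEG}
The following are equivalent: purely exponential growth; $\liminf Q_n>0$; $\int T\,d\nu<\infty$.
\end{proposition}

\begin{proof}
The first condition implies the second. Assume the second. Fix an integer $t$. For each $5$-visible $w\ne*$ with $|w|\le t$, apply Lemma~\ref{lem:insert} with $Z=\{T>t-|w|\}$, $i=4$ and $j=5$. If $E_w$ meets $E_v$ and $|w|\le|v|$, then $|v|\le|w|+O(1)$ or $|v|\ge t-O(1)$. By Lemma~\ref{lem:shadow}(a), these sets have bounded multiplicity. Hence
\[
\sum_{|w|\le t}e^{-\delta|w|}\,\nu(T>t-|w|)\prec1.
\]
Multiply by $e^{-t/n}/n$ and sum over $t$. By Lemma~\ref{lem:shadow}(c),
\[
Q_n\sum_{j\ge1}e^{-j/n}\nu(T>j)\prec1.
\]
Letting $n\to\infty$ shows that $T$ is integrable.

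Finally, if $T$ is integrable, then for some $u$ the left side of \eqref{eq:tight} is at most $1/2$ for all $t$. The shadows of the walls with time in $[t-u,t]$ then cover half the measure, so there are $\succ e^{\delta t}$ such walls.
\end{proof}

\begin{proposition}\label{prop:SPR}
If the action is strongly positively recurrent, then $\nu(T>t)$ decays exponentially.
\end{proposition}

\begin{proof}
Yang \cite[Theorems B and C]{Yang} proved two facts about such an action. First, its growth is purely exponential. Second, there is $c$ such that for every $f\in\Gamma$ the following set $V_f$ has growth rate less than $\delta$. An element $g$ is in $V_f$ if, for some geodesic $[o,go]$, there is no $s\in\Gamma$ with both $so$ and $sfo$ within $c$ of $[o,go]$.

By the first fact and Proposition~\ref{prop:PEG}, $T$ is finite almost everywhere. Suppose that $v\in\cW_4(\xi)$ realizes $T(\xi)$, and take $f=\phi^{2m}$ with $m$ large. If $g_v\notin V_f$, then Lemma~\ref{lem:contract}(c) gives a wall of $\cW_5(o,o_v)$ whose center is far from both $o$ and $o_v$. By (W3) it belongs to $\cW_4(\xi)$, which contradicts the minimality of $|v|$. Thus
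\[
\nu(T>t)\prec\sum_{g\in V_f,\ |g|>t}e^{-\delta|g|}.\qedhere
\]
\end{proof}

\section{Estimates for spike functions}\label{sec:spikes}

We need two estimates for the functions $H(g,\cdot)$. The first says that a spike is nearly constant on the shadow of a later wall. The second bounds the overlap of the spikes that we will subtract.

\subsection*{Oscillation}

\begin{lemma}\label{lem:osc}
There is $\kappa<1$ such that, if $z,z'\in\bX$, $w\in\cW_1(z)\cap\cW_1(z')$ and $d(o,x)\le|w|$, then
\[
|b_z(o,x)-b_{z'}(o,x)|\prec\kappa^{N},\qquad N=N_z(d(o,x),|w|).
\]
\end{lemma}

\begin{proof}
If $d(o,x)<|w|-R$, then $\pi_w(x)<-D$ by (W4), and (W1) bounds the left side by $4D$. In general we move $x$ toward $o$ by at most $R+1$, and see that the left side is bounded. So we may assume that $N$ is large.

Let $\mathcal V$ be the set of $v\in\cW_1(z)$ with $d(o,x)+R<|v|<|w|-R-10D$. It has $N-O(1)$ elements. For $v\in\mathcal V$, (W3) and (W4) give
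\begin{equation}\label{eq:sep}
\pi_v(o),\pi_v(x)<-r+D,\qquad \pi_v(z),\pi_v(o_w),\pi_v(z')>r-2D.
\end{equation}
Let $v_1$ be an earliest element of $\mathcal V$. By (W4), $\pi_v(o_{v_1})<-r+D$ for all but boundedly many $v\in\mathcal V$. For these $v$, a geodesic $[o_{v_1},o_w]$ passes within $D$ of $g_vo$ and $g_v\phi^ko$, by Lemma~\ref{lem:contract}(a) and the choice of $r$. By Definition~\ref{def:exp}, there are functions $\alpha,\beta$ with
\[
d(u_1,u_2)=\alpha(u_1)+\beta(u_2)+O(\kappa^N)\qquad\text{for }u_1\in B(o_{v_1},D),\ u_2\in B(o_w,D).
\]
Let $x'\in\{o,x\}$, and let $y\in X$ be close to $z$ or $z'$. A geodesic $[x',y]$ meets the two balls. It meets them in this order, because $b_y(o_{v_1},o_w)\ge|w|-|v_1|-2D>2D$. Therefore
\[
d(x',y)=\min_{u_1}\big(d(x',u_1)+\alpha(u_1)\big)+\min_{u_2}\big(\beta(u_2)+d(u_2,y)\big)+O(\kappa^N).
\]
So $b_y(o,x)$ is independent of $y$ up to $O(\kappa^N)$.
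\end{proof}

In particular, for $w\in\cW_1(\xi)\cap\cW_1(\xi')$ and $|g|\le|w|$,
\begin{equation}\label{eq:osc}
\left|\frac{H(g,\xi')}{H(g,\xi)}-1\right|\prec\kappa^{N_\xi(|g|,|w|)}.
\end{equation}
Also, if $\cW_1(\xi)$ is infinite, then the sets $\{z\in\bX:w\in\cW_1(z)\}$ shrink to $\xi$ as $w$ runs through $\cW_1(\xi)$. Under purely exponential growth this applies to almost every $\xi$, by Proposition~\ref{prop:PEG} and Lemma~\ref{lem:next}.

\begin{corollary}\label{cor:hitting}
Assume purely exponential growth.
\begin{enumerate}
\item[(a)] Every Patterson--Sullivan measure $\nu''$ satisfies $\nu''\ll\nu$.
\item[(b)] If $\mu$ is non-elementary and $\nu'\ll\nu$ is a $\mu$-stationary probability measure, then $\nu'$ is the hitting measure of $\mu$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $Z$ be compact and $\nu$-null, let $O\supset Z$ be open, and let $\eta>0$. Choose $u$ so that the left side of \eqref{eq:tight}, for $\nu''$, is at most $\eta$ for all $t$. Since shadows shrink, for large $t$ all but $2\eta$ of the $\nu''$-mass of $Z$ is covered by shadows $S_3(w)\subset O$ with $|w|\in[t-u,t]$. By Lemma~\ref{lem:shadow}, $\nu''(Z)\le2\eta+C(u+1)\nu(O)$. Shrink $O$, and then $\eta$.

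(b) Given the sample path, choose $\xi$ with law $\lim g_n\nu'$. The law of $\xi$ is $\nu'$, and its law given the first $n$ steps is $g_n\nu'$. Fix a $3$-visible wall $w\neq*$. By martingale convergence, $g_n\nu'(S_3(w))$ has a positive limit almost surely on the event $\xi\in S_3(w)$. On the other hand, if $\pi_w(g_no)\le2r$, then (W2) and \eqref{eq:markov} give $\nu(g_n^{-1}S_3(w))\prec e^{-\delta d(g_no,o_w)}$. The walk is transient and $\nu'\ll\nu$, so on that event this happens only finitely often. Thus each $w\in\cW_3(\xi)$ belongs to $\cW_2(g_no)$ for large $n$, and $g_no\to\xi$.
\end{proof}

\subsection*{Good elements}
Let $T_0$ be a large integer, to be fixed in Section~\ref{sec:construction}, and put $K=\frac54(T_0+R+D+1)+T_0$.

\begin{definition}
An element $g$ is \emph{good} if, for every $s\ge0$, either $|g|\le\frac54s+K$ or some $w\in\cW_2(go)$ satisfies $s<|g|-|w|\le\frac54s+K$. An integer $t\ge0$ is \emph{spoiled} for $\xi$ if some $w\in\cW_3(\xi)$ has $T_w>T_0$ and $|w|\le t\le|w|+5T_w$.
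\end{definition}

\begin{lemma}\label{lem:unspoiled}
If $t$ is not spoiled for $\xi$, there is a good $g$ with $t<|g|\le t+T_0$ and $m_g(\xi)\le D$.
\end{lemma}

\begin{proof}
Let $w$ be a last wall of $\cW_3(\xi)$ with $|w|\le t$. Lemma~\ref{lem:next} shows that $t<|w|+T_w$, so $T_w\le T_0$. It also gives $w'\in\cW_3(\xi)$ with $t<|w'|\le t+T_0$. Put $g=g_{w'}$.

Given $s$, let $s'=s+T_0+R+D+1$. We may assume that $|g|\ge s'$. Let $v$ be a last wall of $\cW_3(\xi)$ with $|v|\le|g|-s'$. Then $|v|\le t$ and $|g|-|v|<s'+T_v$. If $T_v>T_0$, then $5T_v<t-|v|<s'+T_v$, because $t$ is not spoiled. Hence $T_v\le\max\{T_0,s'/4\}$, and $s<|g|-|v|\le\frac54s+K$. By (W3), $v\in\cW_2(go)$.
\end{proof}

Put $\omega_g=1$ if $g$ is good and $\omega_g=e^{-2\delta|g|}$ otherwise. Define
\[
a_n(\xi)=\sum_{g\in\Gamma_n}\omega_g\,e^{-\delta|g|}H(g,\xi)\,e^{\delta m_g(\xi)/2}.
\]

\begin{lemma}\label{lem:overlap}
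There is $A$, depending on $T_0$, such that the following hold.
\begin{enumerate}
\item[(a)] If $g$ is good and $m\ge0$, there is a wall $w$, possibly $*$, with $|w|\le|g|$ and $d(o_w,go)\le\frac54m+A$, which lies in $\cW_1(\xi)$ whenever $m_g(\xi)\le m$.
\item[(b)] For integers $s<t$, we have $\sum_{s\le n<t}a_n(\xi)\le A\,(1+N_\xi(s,t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use the definition of a good element with $s=m+R$. In the first alternative take $w=*$. In the second, $|w|<|g|-m-R\le(go|\xi)_o-R$, so $w\in\cW_1(\xi)$ by (W3). By (W1), $d(o_w,go)\le|g|-|w|+2D$.

(b) By \eqref{eq:H}, the term of $g$ is $\omega_ge^{-\frac32\delta m_g(\xi)}$. The elements that are not good contribute a bounded total. Assign to each good $g$ the wall $w\in\cW_1(\xi)$ given by (a) for $m=m_g(\xi)$. Up to a constant depending on $T_0$, its term is at most $e^{-\frac65\delta d(o_w,go)}$. Since $d(o_w,go)\ge s-|w|$, Lemma~\ref{lem:shadow}(c) bounds the total assigned to $w$ by a multiple of $e^{-\delta\max\{0,s-|w|\}/5}$. Sum over $|w|\le t$, using Lemma~\ref{lem:shadow}(a).
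\end{proof}

\section{Construction of the random walk}\label{sec:construction}

A probability measure $\mu$ makes $\nu$ stationary exactly when $\sum_g\mu(g)H(g,\cdot)=1$ almost everywhere. We solve this equation one shell $\Gamma_n$ at a time. Let $B$ be the support of $\nu$.

For use in Section~\ref{sec:teich}, we allow $\nu$ to be replaced here by a probability measure $\psi\nu$, and $H$ by its Radon--Nikodym kernel. We require that $\psi$ be continuous and positive on $B$, and that \eqref{eq:osc} still hold on $B$. Then \eqref{eq:H} holds up to a bounded factor, which is all that the other estimates use.

\begin{proposition}\label{prop:construct}
If $\int T\,d\nu<\infty$, then $\nu$ is stationary for a fully supported probability measure $\mu$ with finite first moment. If $T$ has an exponential tail, then $\mu$ can be taken to have finite exponential moment.
\end{proposition}

\subsection*{The recursion}
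Let $\ep>0$ be small, depending on $T_0$. Start with $f_0=1$, and set
\begin{align*}
\mu(g)&=\ep\,\omega_g\,e^{-\delta|g|}\inf_{\xi\in B}\big(f_n(\xi)\,e^{\delta m_g(\xi)/2}\big)\qquad(g\in\Gamma_n),\\
f_{n+1}&=f_n-\sum_{g\in\Gamma_n}\mu(g)H(g,\cdot).
\end{align*}
By construction, $f_{n+1}\ge(1-\ep a_n)f_n$ on $B$. Take $\ep A(1+M)\le1/2$, so that $\ep a_n\le1/2$. By induction, $f_n\ge2^{-n}$ and every $\mu(g)$ is positive. Lemma~\ref{lem:overlap}(b) gives, for $s\le t$,
\begin{equation}\label{eq:slow}
f_t(\xi)\le f_s(\xi)\le e^{2\ep A(1+N_\xi(s,t))}f_t(\xi).
\end{equation}

\begin{lemma}\label{lem:harnack}
Let $\ep$ be small enough. If $\xi,\xi'\in B\cap S_1(w)$ and $t\le|w|$, then $f_t(\xi')\le2f_t(\xi)$.
\end{lemma}

\begin{proof}
For $g\in\Gamma_n$ with $n<t$, we have $N_\xi(|g|,|w|)\ge N_\xi(n,t)-M$. So \eqref{eq:osc} and \eqref{eq:slow} give
\[
|f_t(\xi')-f_t(\xi)|\prec\sum_{n<t}\ep a_n(\xi)f_n(\xi)\kappa^{N_\xi(n,t)}\prec\ep f_t(\xi)\sum_{n<t}a_n(\xi)\big(\kappa e^{2\ep A}\big)^{N_\xi(n,t)}.
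\]
The integers $n$ with a given value of $N_\xi(n,t)$ form an interval. By Lemma~\ref{lem:overlap}(b), the sum of $a_n(\xi)$ over this interval is at most $A(1+M)$. If $\kappa e^{2\ep A}\le\sqrt\kappa$, the right side is therefore $\prec\ep Af_t(\xi)$.
\end{proof}

\begin{lemma}\label{lem:drop}
Let $\ep$ be small enough. There is $c>0$, depending on $T_0$ and $\ep$, such that $f_{t+T_0+1}(\xi)\le(1-c)f_t(\xi)$ whenever $t$ is not spoiled for $\xi\in B$.
\end{lemma}

\begin{proof}
Let $g\in\Gamma_n$ be given by Lemma~\ref{lem:unspoiled}, so that $t\le n\le t+T_0$. For $\xi'\in B$, apply Lemma~\ref{lem:overlap}(a) with $m=m_g(\xi')+D$. We get $w\in\cW_1(\xi)\cap\cW_1(\xi')$ such that $u=\lfloor|w|\rfloor$ satisfies $0\le n-u\le\frac54m+A+1$. By Lemma~\ref{lem:harnack} and \eqref{eq:slow},
\[
f_n(\xi)\le f_u(\xi)\le2f_u(\xi')\le2e^{2\ep A(1+M(n-u+1))}f_n(\xi').
\]
If $5\ep AM\le\delta$, the right side is at most a constant multiple of $f_n(\xi')e^{\delta m_g(\xi')/2}$. Thus the infimum defining $\mu(g)$ is at least a constant multiple of $f_n(\xi)$. Since $m_g(\xi)\le D$, we get $\mu(g)H(g,\xi)\ge cf_n(\xi)$.
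\end{proof}

\subsection*{The moment bound}

\begin{proof}[Proof of Proposition~\ref{prop:construct}]
Choose $a_0\in[0,1]$ with $\int Te^{6a_0T}d\nu<\infty$, taking $a_0>0$ if $T$ has an exponential tail. For $0\le a\le a_0$ and $J\in\mathbb N$, put
\[
I=\sum_{0\le t<J}e^{at}\int f_t\,d\nu=I_1+I_2,
\]
where $I_1$ is the contribution of the pairs $(t,\xi)$ with $t$ spoiled for $\xi$. We will bound $I$ independently of $J$.

Let $\chi(T)=6Te^{6a_0T}\mathbf 1_{T>T_0}$. For a wall $w\in\cW_3(\xi)$ and $u=\lfloor|w|\rfloor$, the times spoiled by $w$ contribute at most $e^{au}f_u(\xi)\chi(T_w)$. By Lemma~\ref{lem:harnack}, $f_u$ is constant on $B\cap S_3(w)$ up to a factor $2$. So \eqref{eq:cond} and Lemma~\ref{lem:shadow}(a) give
\[
I_1\prec\int\chi(T)\,d\nu\ \sum_{|w|<J}e^{a\lfloor|w|\rfloor}\int_{S_3(w)}f_{\lfloor|w|\rfloor}\,d\nu\prec I\int\chi(T)\,d\nu.
\]
The implied constants do not depend on $T_0$ or $\ep$. We now fix $T_0$ so large that $I_1\le I/4$. Then we fix $\ep$ and $c$ as in the two lemmas.

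Put $T_1=T_0+1$. By Lemma~\ref{lem:drop},
\[
cI_2\le\sum_{t<J}e^{at}\int(f_t-f_{t+T_1})\,d\nu\le T_1+(1-e^{-aT_1})I\le T_1+aT_1I.
\]
For $a=\min\{a_0,c/(4T_1)\}$ we obtain $I\le I/2+T_1/c$. Hence
\[
\sum_{t\ge0}e^{at}\int f_t\,d\nu\le2T_1/c.
\]
Now $\int f_t\,d\nu=1-\mu\{|g|<t\}$. So $\mu$ is a probability measure, $\sum\mu(g)H(g,\cdot)=1$ almost everywhere, and $\sum_te^{at}\mu\{|g|\ge t\}<\infty$.
\end{proof}

\section{Walks of maximal entropy}\label{sec:converse}

We now start from a random walk and recover the recurrence of the action. We treat first moments, and then exponential moments.

\begin{proof}[Proof of Theorem~\ref{thm:equality}]
Suppose that $h=\delta\ell$. By (R2), the sequence $\EE|g_j|-C$ is superadditive for some $C$, so $\EE|g_j|\le j\ell+C$. With (R3), this gives
\[
\EE\big[\log\Phi(g_j)+\delta|g_j|\big]\le\delta C\qquad(j\ge0).
\]
Consider two probability measures on $\Gamma$:
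\[
\bar\mu_n=\frac1n\sum_{j<n}\mu^{*j},\qquad\lambda_n(g)=\frac{e^{-(\delta+1/n)|g|}}{nQ_n}.
\]
By transience, $\bar\mu_n\prec\Phi/n$. Their relative entropy therefore satisfies
\begin{align*}
0\le\int\log\frac{\bar\mu_n}{\lambda_n}\,d\bar\mu_n&\le\log Q_n+\int\Big(\log\Phi(g)+\delta|g|+\frac{|g|}n\Big)d\bar\mu_n(g)+O(1)\\
&\le\log Q_n+O(1).
\end{align*}
Thus $Q_n$ is bounded below, and the growth is purely exponential by Proposition~\ref{prop:PEG}. Since $Q_n$ is bounded above, so is the relative entropy.

Push both measures to the orbit, and take weak limits $\nu'$ of $\bar\mu_n$ and $\nu''$ of $\lambda_n$ along a common subsequence. Then $\nu'$ is $\mu$-stationary. Since $nQ_n\to\infty$, the measure $\nu''$ is a Patterson--Sullivan measure. Relative entropy is lower semicontinuous, so $\nu'\ll\nu''$. By Corollary~\ref{cor:hitting}, $\nu'\ll\nu$ and $\nu'$ is the hitting measure.

Conversely, suppose that the hitting measure $\nu'$ exists. For $\eta,u>0$, put
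\begin{equation}\label{eq:En}
\begin{gathered}
A_n=\big\{g:\mu^{*n}(g)\ge e^{-(h+\eta)n},\ \big||g|-\ell n\big|\le\eta n\big\},\\
E_n=\bigcup_{g\in A_n}\{\xi:m_g(\xi)\le u\}.
\end{gathered}
\end{equation}
By the Shannon theorem for random walks \cite{KV} and (R2), $\nu'(E_n)\ge1-O(1/u)-o(1)$. By \eqref{eq:markov}, $\nu(E_n)\le e^{2\delta u+(h+\eta)n-\delta(\ell-\eta)n}$. If $h<\delta\ell$, this tends to zero for small $\eta$, so $\nu'\not\ll\nu$.
\end{proof}

\begin{proposition}\label{prop:converse}
Suppose that a non-elementary $\mu$ with finite exponential moment has hitting measure $\nu'\ll\nu$. Then the action is strongly positively recurrent.
\end{proposition}

\begin{proof}
The growth is purely exponential, by Theorem~\ref{thm:equality}. By \eqref{eq:tight}, there is $u$ such that, for every $\tau$, the set $\cW_3(\xi)$ has a time in $[\tau-u,\tau]$ with $\nu'$-probability at least $3/4$. Define
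\begin{align*}
q(t)&=\nu\{\xi:\cW_1(\xi)\text{ has no time in }(t,4t]\},\\
q'(t)&=\liminf_{\tau\to\infty}\nu'\{\xi:\cW_2(\xi)\text{ has no time in }[\tau,\tau+t]\}.
\end{align*}

\emph{Step 1: it suffices to show that $q$ decays exponentially.}
Let $\varrho=2D$, and let $g\in\Gamma^\varrho\cap\Gamma_n$ with $n$ large. Take a $6$-visible wall $v$ centered near $go$, and let $\xi\in S_1(v)$. Suppose that $w\in\cW_1(\xi)$ has time in $(n/8,n/2]$. By (W4) and (W3), $\pi_w<-D$ on $B(o,\varrho)$ and $\pi_w>D$ on $B(go,\varrho)$. So every geodesic between these balls meets $B(o_w,D)$, contrary to $g\in\Gamma^\varrho$. Thus no such $w$ exists, and Lemma~\ref{lem:shadow} gives $\#(\Gamma^\varrho\cap\Gamma_n)\prec e^{\delta n}q(n/8)$.

\emph{Step 2: $q(t)\prec q'(t)$ for large $t$.}
Apply Lemma~\ref{lem:insert}, with the set defining $q(t)$, to each $3$-visible wall with time in $[\tau-u,\tau]$. For $\zeta\in E_w$, the set $\cW_2(\zeta)$ has no time in $[\tau+2t,\tau+3t]$. Since shadows shrink almost everywhere, every continuous $\psi\ge0$ satisfies
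\[
\sum_w\int_{E_w}\psi\,d\nu\ge c\,q(t)\sum_w\int_{S_3(w)}\psi\,d\nu-o(1)\qquad(\tau\to\infty),
\]
with $c>0$ independent of $\psi$ and $t$. These shadows have multiplicity at most $M(u+1)$. So the inequality extends by $L^1$ approximation to $\psi=d\nu'/d\nu$. For that function the sum on the right is at least $3/4$, and Step~2 follows.

\emph{Step 3: $q'$ decays exponentially.}
We use the following consequence of (W1) and (W2), and its analogue with the ends $x,y$ exchanged. If $w\in\cW_1(x,y)$, then $(y|z)_{o_w}\ge d(o_w,y)-(x|z)_y-2D$, so
\begin{equation}\label{eq:transfer}
d(o_w,y)>(x|z)_y+R+2D\quad\Longrightarrow\quad|\pi_w(z)-\pi_w(y)|\le D.
\end{equation}

Put $\eta=\ell/200$, fix a large $m$, and write $x_i=g_{im}o$ and $d_i=d(x_i,x_{i+1})$. Let $\xi$ be the limit of the walk. Call $i$ \emph{marked} if some wall $w$ has $\pi_w(x_i)<-3r$ and $\pi_w(x_{i+1})>3r-D$, with $o_w$ at distance at least $\ell m/4$ from both points. These events are independent and have the same probability. It is at least $1/2$ for large $m$: take a wall of $\cW_3(\xi)$ with time in $[\ell m/2-u,\ell m/2]$, and use (R2) and (W3).

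By (R1) and Cram\'er's theorem, the following hold outside an event of probability exponentially small in $n$. At least $n/4$ indices in $[n,2n)$ are marked, and
\[
(\ell-\eta)jm\le d(o,x_j)\le\sum_{i<j}d_i\le(\ell+\eta)jm\qquad(n\le j\le3n).
\]
Put $\alpha_i=(o|x_{i+1})_{x_i}$ and $\beta_i=(x_i|x_{3n})_{x_{i+1}}$. By telescoping,
\[
\sum_{i<3n}(\alpha_i+\beta_i)=\sum_{i<3n}d_i-d(o,x_{3n})\le6\eta nm.
\]
So some marked $i\in[n,2n)$ has $\alpha_i+\beta_i<\ell m/8$. By \eqref{eq:transfer}, its wall satisfies $\pi_w(o)<-3r+D$ and $\pi_w(x_{3n})>3r-2D$. Also $d(o,x_i)-2D\le|w|\le\sum_{j\le i}d_j+2D$. Hence $o_w$ is at distance at least $\ell nm/2$ from both $o$ and $x_{3n}$.

Now divide the whole walk into stretches of $3nm$ steps. Call a stretch \emph{fine} if its endpoints are within $4\ell nm$ of each other, and some wall of $\cW_2(\xi)$ is centered within $4\ell nm$ of its initial point. Apply the preceding paragraph to a stretch. Then use \eqref{eq:transfer} and the exponential tails in (R2) to replace its endpoints by $o$ and $\xi$. This shows that each stretch is fine, except with probability $O(e^{-cn})$.

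Suppose that the distances from $o$ to the endpoints of a fine stretch lie on both sides of $\tau$. Then $\cW_2(\xi)$ has a time within $8\ell nm$ of $\tau$. By Cauchy--Schwarz, the stretches that are not fine, among the first $J$, have expected total displacement $O(Jne^{-cn/2})$. The first $J$ stretches reach distance $3\ell nmJ+o(J)$ from $o$. Averaging over $\tau$ and letting $J\to\infty$, we get $q'(16\ell nm)=O(e^{-cn/2})$. Since $q'$ is nonincreasing, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both versions, (i) implies (ii) by Propositions~\ref{prop:PEG}, \ref{prop:SPR} and~\ref{prop:construct}, together with Corollary~\ref{cor:hitting}(b). Theorem~\ref{thm:equality} shows that (ii) implies (iii). Finally, (iii) implies (i) by Theorem~\ref{thm:equality} and Proposition~\ref{prop:converse}.
\end{proof}

\section{Teichm\"uller space}\label{sec:teich}

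Let $X$ be the Teichm\"uller space of $S$. We check Definition~\ref{def:exp} for pseudo-Anosov maps, and then prove Theorem~\ref{thm:mod}. As in \cite[\S6]{ER}, we measure a change of foliation by its effect on intersection numbers.

We use the following facts. The space $\PMF$ embeds in $\partial X$ by $b_F(x,y)=\frac12\log(\Ext_xF/\Ext_yF)$ \cite{LiuSu}. We have $i(F,G)^2\le\Ext_xF\cdot\Ext_xG$. Together with Kerckhoff's formula, this gives
\begin{equation}\label{eq:kerck}
e^{d(x,y)}=\max_{F,G}\frac{i(F,G)}{\sqrt{\Ext_xG\cdot\Ext_yF}}.
\end{equation}
The maximum is attained at the two foliations of $[x,y]$, for which $b_F(x,y)=b_G(y,x)=d(x,y)$. Intersection number is locally Lipschitz in train-track coordinates \cite{LuoStong}. Intersection with a suitable finite set of curves gives a homogeneous piecewise linear, hence bi-Lipschitz, embedding of $\MF$ \cite{FLP}. We call such a set a \emph{coordinate system}. Finally, pseudo-Anosov maps are contracting \cite{Min}.

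\subsection*{Contraction of cross-ratios}
Fix a pseudo-Anosov map $\phi$ with attracting and repelling foliations $F_\pm$. For $V\subset\PMF$, put
\[
\Delta_V(F,F')=\sup_{G,G'\in V}\log\frac{i(F,G)\,i(F',G')}{i(F,G')\,i(F',G)}.
\]
This plays the role of the Hilbert metric in Birkhoff's contraction argument.

\begin{lemma}\label{lem:birkhoff}
There are compact neighborhoods $U^\pm$ of $F_\pm$, with $i>0$ on $U^+\times U^-$, and $j\ge1$, such that $\phi^{-j}U^-\subset U^-$ and $\Delta_{\phi^{-j}U^-}\le\frac12\Delta_{U^-}$ on $U^+\times U^+$.
\end{lemma}

\begin{proof}
Take $U^\pm$ small. On $U^+$, the function $\Delta_{U^-}$ is comparable to a piecewise linear metric. The upper bound holds because $i$ is Lipschitz and positive there. The lower bound holds because a negative power of $\phi$ carries a coordinate system into $U^-$.

Since $\Delta_{\phi^{-j}U^-}(F,F')=\Delta_{U^-}(\phi^jF,\phi^jF')$, it suffices to show that the Lipschitz constant of $\phi^j$ near $F_+$ tends to zero. A neighborhood of $F_+$ is carried by the finitely many diagonal extensions of an invariant train track. A power of $\phi$ maps the cone of each extension linearly into itself. It is Perron--Frobenius on the original track and preserves the weights of the diagonals; see \cite[\S4]{MM}. So on each cone $F_+$ is the eigenvector of a simple dominant eigenvalue, and the claim follows.
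\end{proof}

\begin{lemma}\label{lem:cross}
For every $c>0$ there are $k$, $C$ and $\kappa<1$ with the following property. Suppose that $[x,y]$ passes within $c$ of $go$ and $g\phi^ko$ for $n\ge1$ distinct $g$. If $b_F(x,y)$ and $b_{F'}(x,y)$ are at least $d(x,y)-c$, then
\[
\Delta_V(F,F')\le C\kappa^n,\qquad\text{where }V=\{G:b_G(y,x)\ge d(x,y)-c\}.
\]
\end{lemma}

\begin{proof}
The statement is a bound on a cross-ratio, and it is symmetric under reversal of $[x,y]$. So we may assume that, for at least half of the elements, the geodesic passes $go$ first. Write $k=2m$ and $s=g\phi^m$. Let $u^-,u,u^+$ be points of $[x,y]$ near $s\phi^{-m}o$, $so$, $s\phi^mo$. By contraction, the distances involved depend only on $c$. For $v\in[x,y]$, put
\[
V(v)=\{G:b_G(y,v)\ge d(v,y)-b\},
\]
with $b\ge c$ to be chosen. These sets increase as $v$ moves toward $y$, and they contain $V$.

We have $b_F(u,u^+)\ge d(u,u^+)-c$. So for large $m$, both $s^{-1}F$ and $F_+$, normalized at $o$, have small extremal length at $\phi^mo$. Their intersection number is then small, and $F\in sU^+$. The same holds for $F'$. For $G\in sU^-$, compactness gives
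\[
\Ext_uF\cdot\Ext_uG\prec i(F,G)^2\le\Ext_yF\cdot\Ext_yG.
\]
Hence $b_G(y,u)\ge b_F(u,y)-O(1)$. So $sU^-\subset V(u^+)$ for some $b$ depending only on $c$. Fix this $b$. After increasing $m$, the argument used for $F$ gives $V(u^-)\subset s\phi^{-j}U^-$.

By properness, we can select $n'\succ n$ of the elements, say $s_1,\dots,s_{n'}$, whose segments $[u^-,u^+]$ are disjoint and occur in this order. Then $V\subset s_1U^-$ and $s_iU^-\subset s_{i+1}\phi^{-j}U^-$. Lemma~\ref{lem:birkhoff} gives
\[
\Delta_V(F,F')\le2^{1-n'}\Delta_{s_{n'}U^-}(F,F')\prec2^{-n'}.\qedhere
\]
\end{proof}

\begin{corollary}
Every pseudo-Anosov map is exponentially contracting.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:cross} with $4c$. For $x'\in B(x,c)$ and $y'\in B(y,c)$, the maximum in \eqref{eq:kerck} may be restricted to those $F,G$ with $b_F(x,y),b_G(y,x)\ge d(x,y)-4c$. On these, $\log i(F,G)$ is a function of $F$ plus a function of $G$, up to $O(\kappa^n)$. So $d(x',y')$ is a function of $x'$ plus a function of $y'$, up to the same error.
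\end{proof}

\subsection*{Thurston measure}
The action of $\Gamma=\Mod(S)$ has $\delta=\dim\MF$ and is strongly positively recurrent; see \cite{ABEM}, \cite[Theorem 1.7]{EMR} and \cite{ACT}. The kernel of $\nu_\rho$ is $(\rho(F)/\rho(g^{-1}F))^\delta$. So $\nu=\nu_{\sqrt{\Ext_o}}$ is a Patterson--Sullivan measure, and $\nu_\rho=\psi\nu$ with $\psi$ positive and Lipschitz on $\PMF$. A non-elementary walk converges in Thurston's compactification to a uniquely ergodic foliation \cite{KM}. It converges to the same point in $\bX$ \cite{Miy}, so the two notions of hitting measure agree.

\begin{lemma}\label{lem:word}
For $0<p<1$, we have $\sum_{g\in\Gamma_n}\|g\|^p\prec(n+1)e^{\delta n}$.
\end{lemma}

\begin{proof}
Let $\sys(x)$ be the least extremal length of a curve on $x$. If $d(x,x')\le1$, then short markings of $x$ and $x'$ are at distance $O(1/\sys(x))$ in the marking graph \cite{Raf}. Let $x_j(q)$ be the point at time $j$ on the geodesic of a unit-area differential $q$. If $x_0(q)$ is boundedly close to $o$ and $x_n(q)$ to $go$, it follows that
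\begin{equation}\label{eq:word}
\|g\|^p\prec\sum_{j=0}^n\sys(x_j(q))^{-p}.
\end{equation}
A differential with $\sys\le t^2$ has a saddle connection of length at most $t$. Such differentials have Masur--Veech measure $O(t^2)$ \cite{MS}, so $\sys^{-p}$ is integrable over moduli space.

Let $g\in\Gamma_n$ with $n$ large. By Lemma~\ref{lem:contract}(d), there are walls $v,w$ centered near $o,go$ with $\pi_v(go)>5r$ and $\pi_w(o)<-5r$. Consider the pairs $(G,F)$ with $\pi_v(G)<-5r$ and $\pi_w(F)>5r$. They have $\nu\times\nu$-measure $\succ e^{-\delta n}$. By (W1) and (W2), both walls separate $G$ from $F$, so the geodesic from $G$ to $F$ passes within $D$ of both centers. With $F,G$ normalized at $o$, Masur--Veech measure is a multiple of $i(F,G)^{-\delta}\,d\nu\,d\nu\,dt$, and $i(F,G)\le1$. Hence \eqref{eq:word} holds on a set of differentials of measure $\succ e^{-\delta n}$, based near $o$. These sets have bounded multiplicity as $g$ varies in $\Gamma_n$. Integrate, and use flow invariance.
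\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
(a) The kernel of $\nu_\rho$ is $H(g,F)\psi(g^{-1}F)/\psi(F)$, and we must check \eqref{eq:osc} for it. It suffices to show that $g^{-1}F$ and $g^{-1}F'$ are $O(\kappa^{N_F(|g|,|w|)})$-close in $\PMF$, for all $F,F'\in S_1(w)$ and $|g|\le|w|$.

Choose one coordinate system close to $F_+$ and another close to $F_-$. There is $c_0>0$ such that every foliation has intersection at least $c_0$ with all curves of one of them, everything being normalized at $o$. Take such a system for $g^{-1}F$, and let $G$ run over its translate by $g$. As in the proof of Lemma~\ref{lem:cross}, the numbers $b_F(go,o_w)$, $b_{F'}(go,o_w)$ and $b_G(o_w,go)$ are at least $d(go,o_w)-c$ once $|g|<|w|-R$, where $c=2D+\log(1/c_0)$. This $c$ does not depend on $r$. So we may take $r\ge|\phi^k|+10D$ and $n_0\ge k$ also for the $k$ that Lemma~\ref{lem:cross} assigns to $c$. By \eqref{eq:sep}, that lemma applies to $[go,o_w]$ with $n=N_F(|g|,|w|)-O(1)$, and it gives the required closeness.

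Propositions~\ref{prop:SPR} and~\ref{prop:construct} and Corollary~\ref{cor:hitting} now give $\mu$, with finite exponential moment. By construction, $\mu(g)\prec e^{-\delta|g|}$. For $0<p<p'<1$, H\"older's inequality and Lemma~\ref{lem:word} give
\[
\sum_{g\in\Gamma_n}\mu(g)\|g\|^p\prec\mu(\Gamma_n)^{1-p/p'}(n+1)^{p/p'},
\]
which is summable in $n$.

(b) Let $A_n$ and $E_n\subset\PMF$ be as in \eqref{eq:En}, and put $t_n=e^{-2(\ell+\eta)n}$. We have $\sqrt{\Ext_{go}F}=\max\{i(F,G):\Ext_{go}G=1\}$. So this function of $F$ is $O(e^{|g|})$-Lipschitz on $\{\Ext_o=1\}$. On this sphere, $m_g(F)\le u$ means $\sqrt{\Ext_{go}F}\le e^{2u-|g|}$. Therefore, for $g\in A_n$, the $t_n$-neighborhood of $\{m_g\le u\}$ lies in $\{m_g\le u+O(1)\}$.

Balls of radius $t$ have $\nu$-measure $\succ t^{\delta-1}$. By \eqref{eq:markov}, the set $E_n$ is covered by
\[
O\big(t_n^{-(\delta-1)}e^{(h+\eta)n-\delta(\ell-\eta)n}\big)
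\]
balls of radius $t_n$. So $\limsup E_n$ has Hausdorff dimension at most $\delta-1-(\delta\ell-h)/(2\ell)+O(\eta)$. Its hitting measure is at least $1-O(1/u)$. Let $u\to\infty$ and then $\eta\to0$. The last assertion of (b) follows from Theorem~\ref{thm:equality}.

(c) A finite first word moment implies a finite first Teichm\"uller moment. The hitting measure is singular by \cite{GMT}, so $h<\delta\ell$ by Theorem~\ref{thm:equality}. Now apply (b).
\end{proof}

\end{document}
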